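\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\numberwithin{equation}{section}
\parskip\medskipamount

\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{open}[lemma]{Question}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\Z}{\mathbb Z}

\begin{document}
\title{Reversibility of geodesic motion:\\ Poincar\'e series as Green functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a non-elementary discrete group of isometries of a proper CAT$(-1)$ space, with finite critical exponent $\delta$. We show that for small $\eps>0$ there is a symmetric measure $\mu$ on $\Gamma$ with $\sum_{n\ge1}\mu^{*n}(g)=\eps e^{-\delta d(o,go)}$ for all $g$. It is a probability measure iff $\Gamma$ is of divergence type, and its random walk then follows a Patterson--Sullivan geodesic at sparse random times. This solves the type problem for covers in variable curvature: the Poincar\'e series of a subgroup $H$ diverges at $\delta$ iff a reversible walk on $H\backslash\Gamma$ is recurrent. For convex cocompact $\Gamma$ one may use simple random walk. In that case the growth gap of $H$ is also comparable to the spectral gap of its Schreier graph.
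\end{abstract}

\paragraph*{Keywords:} {\small Poincar\'e series, Green function, Patterson--Sullivan measure, recurrence, cogrowth.}

\section{Introduction}
Let $\Gamma$ act discretely on a negatively curved space $X$, with critical exponent $\delta$. Our subject is the Poincar\'e series $P_H(s)=\sum_{h\in H}e^{-sd(o,ho)}$ of a subgroup $H\le\Gamma$. For non-elementary $H$, the Hopf--Tsuji--Sullivan dichotomy \cite{Rob} says that $P_H(\delta)=\infty$ exactly when the geodesic flow of the cover $H\backslash X$ is recurrent for the lifted Bowen--Margulis measure. Deciding for which $H$ this happens is the \emph{type problem} for covers.

In real hyperbolic space and in regular trees the problem is well understood. There $e^{-sd}$ behaves like a resolvent kernel of the Laplacian, which makes the potential theory of reversible processes available \cite{Sul,LS,BL,Gri,Bro}. A typical conclusion is the following.

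\begin{fact}[see \cite{Sul,LS,Woe}]\label{f:classical}
Let $\Gamma$ be a cocompact lattice of real hyperbolic space, or a free group of finite rank at least two acting on its Cayley tree. Then $P_H(\delta)=\infty$ iff simple random walk on the Schreier graph of $H$ is recurrent.
\end{fact}

In variable curvature the link with the Laplacian is lost, and a general CAT$(-1)$ space has no Laplacian at all. Parts of the picture have been recovered by other means. Rees \cite{Rees} and Guivarc'h \cite{Gui} studied the recurrence of Galois covers through symbolic dynamics, and Jaerisch \cite{Jae} proved in a symbolic setting that recurrence forces amenability. The equivalence between $\delta_H=\delta$ and co-amenability of $H$ was obtained in growing generality in \cite{Rob2,RT,Sta,DS,CDS,CDST}. Closest to the present work, Connell and Muchnik \cite{CM} showed that the Patterson--Sullivan measure of a divergent group is stationary for some random walk, which has a first moment in the cocompact case. Li \cite[Appendix]{LNP} obtained an exponential moment for convex cocompact Kleinian groups. These constructions neither give a symmetric walk nor identify its Green function.

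One may therefore ask whether the Poincar\'e series is still the Green function of a reversible process. We prove that it is, exactly, and for every non-elementary discrete group with $\delta<\infty$ (Theorem \ref{t:green}). We deduce a solution of the type problem for arbitrary subgroups, which takes an explicit form for geometrically finite groups with a parabolic gap (Theorem \ref{t:type}). We also obtain a sharp quantitative form of the amenability criterion (Theorem \ref{t:gap}). To the best of our knowledge these statements are new even for closed surfaces of variable curvature.

The obstacle is that a geodesic never backtracks and never entirely forgets its past. The first feature is shared by the non-backtracking random walk. Hermon \cite{Her} showed that this walk becomes reversible when it is observed at suitable rare random times, and can then be compared with simple random walk. Our aim is similar. Because of the second feature we have no regeneration times to use. Instead we compute the kernel that the observed chain must have, and prove that this kernel is positive.

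\subsection{Basic definitions}
Throughout, $X$ is a proper CAT$(-1)$ space with base point $o$, and $\Gamma$ is a non-elementary discrete group of isometries of $X$ with limit set $\Lambda$. Write $|g|=d(o,go)$. The \emph{exponent} $\delta_A$ of $A\subseteq\Gamma$ is the infimum of those $s\ge0$ for which $P_A(s):=\sum_{g\in A}e^{-s|g|}<\infty$. We assume that $\delta:=\delta_\Gamma$ is finite. It is always positive.

The Gromov product is $(x|y)=\frac12(d(o,x)+d(o,y)-d(x,y))$. It extends continuously to the boundary, and inside it we write $g$ for $go$. Put $b_\xi(g)=|g|-2(g|\xi)$. A probability measure $\nu$ on $\Lambda$ is \emph{conformal} if
\[\frac{d(g\nu)}{d\nu}(\xi)=e^{-\delta b_\xi(g)}\qquad\text{for all }g\in\Gamma.\]
A measure $m$ on $\Gamma$ is \emph{symmetric} if $m(g)=m(g^{-1})$, and $|m|$ denotes its mass. If $|m|=1$, the \emph{$m$-walk} is $Z_n=g_1\cdots g_n$ with independent increments of law $m$. It projects to a Markov chain $HZ_n$ on $H\backslash\Gamma$, which is reversible when $m$ is symmetric.

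\subsection{Our results}
We shall refer to three conditions.
\begin{itemize}
\item[(D)] $\Gamma$ is of \emph{divergence type}: $P_\Gamma(\delta)=\infty$.
\item[(S)] $\Gamma$ is \emph{strongly positively recurrent}: $\delta_{E_R}<\delta$ for some $R>0$. Here $E_R$ is the set of $g$ for which some geodesic segment from $\bar B(o,R)$ to $\bar B(go,R)$ has interior disjoint from $\Gamma\bar B(o,R)$.
\item[(G)] $\Gamma$ is geometrically finite, and representatives $\Pi_1,\dots,\Pi_J$ of the conjugacy classes of maximal parabolic subgroups satisfy $\delta_{\Pi_j}<\delta$.
\end{itemize}
It is known that (G) implies (S) and that (S) implies (D) \cite{ST,CDST}. Convex cocompact groups satisfy (G) with $J=0$. Under (D) there is a unique conformal measure $\nu$, the \emph{Patterson--Sullivan measure} \cite{Rob}.

\begin{maintheorem}\label{t:green}
There is $\eps_0>0$ with the following property. For every $\eps\in(0,\eps_0]$ and $s\in[\delta,\delta+1]$ there is a unique measure $\mu_s$ on $\Gamma$ such that
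\begin{equation}\label{e:main}
\sum_{n\ge1}\mu_s^{*n}(g)=\eps e^{-s|g|}\qquad\text{for all }g\in\Gamma.
\end{equation}
It is symmetric and charges every element, and $|\mu_s|=1-(1+\eps P_\Gamma(s))^{-1}$. In particular, $\mu:=\mu_\delta$ is a probability measure iff \textup{(D)} holds.
\end{maintheorem}

From now on $\eps$ is fixed and sufficiently small.

\begin{maintheorem}\label{t:boundary}
Assume \textup{(D)} and let $(Z_n)$ be the $\mu$-walk.
\begin{itemize}
\item[(i)] The Martin boundary of the walk is $\Lambda$, and its Poisson boundary is $(\Lambda,\nu)$. The sequence $Z_no$ converges a.s.\ to a point $\xi$ of law $\nu$. Given $\xi$, the expected number of visits to $g$ at positive times is $\eps e^{-2\delta(|g|-(g|\xi))}$.
\item[(ii)] The limit of $r^{-1}\sum_{|g|\le r}e^{-\delta|g|}$ as $r\to\infty$ exists. It is positive iff $\sum_g\mu(g)|g|<\infty$.
\item[(iii)] If \textup{(S)} holds, then $\sum_g\mu(g)e^{\eta|g|}<\infty$ for some $\eta>0$.
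\end{itemize}
If \textup{(D)} fails, then no conformal measure is stationary for an irreducible random walk on $\Gamma$.
\end{maintheorem}

Under (G), let $S$ be a finite symmetric set such that $Q:=S\cup\Pi_1\cup\dots\cup\Pi_J$ generates $\Gamma$. The \emph{network of $H$} has vertex set $H\backslash\Gamma$ and Laplacian
\[\Delta_Hf(y)=\sum_{q\in Q}e^{-\delta|q|}\big(f(y)-f(yq)\big).\]
When $J=0$ this is the Schreier graph, with conductances bounded above and below. We write $\mathbf 1_H$ for the indicator of the base vertex.

\begin{maintheorem}\label{t:type}
Let $H$ be any subgroup of $\Gamma$.
\begin{itemize}
\item[(i)] Under \textup{(D)}, $P_H(\delta)=\infty$ iff the $\mu$-walk on $H\backslash\Gamma$ is recurrent.
\item[(ii)] Under \textup{(G)}, there is $C$, independent of $H$, such that for all $t\in(0,1]$
\[C^{-1}P_H(\delta+t)\le\big\langle\mathbf 1_H,(t+\Delta_H)^{-1}\mathbf 1_H\big\rangle\le CP_H(\delta+t).\]
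Hence $P_H(\delta)=\infty$ iff the network of $H$ is recurrent.
\item[(iii)] If $\Gamma$ is convex cocompact, then $P_H(\delta)=\infty$ iff simple random walk on the Schreier graph of $H$ is recurrent.
\end{itemize}
\end{maintheorem}

Let $\rho_H$ be the spectral radius of the $\mu$-walk on $H\backslash\Gamma$. By Kesten's criterion, $\rho_H=1$ iff $H$ is co-amenable.

\begin{maintheorem}\label{t:gap}
There is $C$ such that the following hold for all $H\le\Gamma$.
\begin{itemize}
\item[(i)] Under \textup{(D)}, $\delta-\delta_H\le C(1-\rho_H)$.
\item[(ii)] Under \textup{(S)}, also $1-\rho_H\le C(\delta-\delta_H)$.
\item[(iii)] Under \textup{(G)}, $C^{-1}\inf\mathrm{spec}\,\Delta_H\le\delta-\delta_H\le C\inf\mathrm{spec}\,\Delta_H$.
\end{itemize}
\end{maintheorem}

\begin{remark}\rm
Under (S), the equivalence $\delta_H=\delta\Leftrightarrow\rho_H=1$ is the main theorem of \cite{CDST}, where it is proved for all proper geodesic Gromov hyperbolic spaces. The new point in Theorem \ref{t:gap} is the two-sided linear bound. In Theorem \ref{t:boundary}(ii), positivity of the limit amounts to finiteness of the Bowen--Margulis measure, at least when the length spectrum is non-arithmetic \cite{Rob}.
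\end{remark}

\subsection{Open problems and remarks}
Our first corollary requires no finiteness assumption on $\Gamma\backslash X$.

\begin{corollary}\label{c:normal}
Let $N$ be a normal subgroup of $\Gamma$ with $P_N(\delta)=\infty$. Then every finitely generated subgroup of $\Gamma/N$ is virtually trivial, virtually $\Z$ or virtually $\Z^2$.
\end{corollary}

A (pseudo-)metric space is \emph{strongly hyperbolic} \cite{NS} if there is $a>0$ such that, for every base point,
\begin{equation}\label{e:SH}
e^{-a(x|y)}\le e^{-a(x|z)}+e^{-a(z|y)}\qquad\text{for all }x,y,z.
\end{equation}
The \emph{Green metric} of a walk is minus the logarithm of its hitting probabilities. Green metrics of finitely supported symmetric walks on hyperbolic groups are strongly hyperbolic \cite{NS}. They are also dense among metric structures \cite{CMR}. Allowing an exponential tail gives an exact converse.

\begin{corollary}\label{c:metric}
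Let $d$ be a left-invariant strongly hyperbolic metric on a non-elementary hyperbolic group, quasi-isometric to a word metric, with exponent $\delta$. Then there is a symmetric walk with an exponential moment whose Green metric equals $\delta d+\mathrm{const}$ off the diagonal.
\end{corollary}

Our method does not answer the following questions.

\begin{open}
Is every word metric on a non-elementary hyperbolic group at bounded distance from a multiple of a Green metric?
\end{open}

\begin{open}
Does Theorem \ref{t:gap} hold for rank one CAT$(0)$ groups, or for the mapping class group acting on Teichm\"uller space?
\end{open}

The parabolic edges cannot be left out of the network.

\begin{example}\rm
Let $\Gamma$ uniformize the thrice punctured sphere and let $H=[\Gamma,\Gamma]$. The Schreier graph is $\Z^2$, which is recurrent. However $\delta=1$, and $e^{-|p^n|}\asymp n^{-2}$ for a parabolic $p$. The network thus has Cauchy jumps in three directions and is transient. Theorem \ref{t:type} recovers the theorem of Lyons and McKean \cite{LM} that this cover is transient.
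\end{example}

\subsection{Organization of the paper}
Known facts are collected in \S\ref{s:facts}, and the approach is outlined in \S\ref{s:overview}. The core of the paper is \S\ref{s:kernel}, which deals only with metric spaces. Theorems \ref{t:green}--\ref{t:gap} are proved in \S\ref{s:p1}--\ref{s:p4}. Two geometric lemmas are postponed to the appendix.

\section{Some facts about negative curvature and random walks}\label{s:facts}
\begin{fact}[\cite{NS}]\label{f:SH}
Every CAT$(-1)$ space is strongly hyperbolic.
\end{fact}
Note that \eqref{e:SH} implies
\begin{equation}\label{e:hyp}
(x|y)\ge\min\{(x|z),(z|y)\}-\kappa,\qquad\kappa:=a^{-1}\log2.
\end{equation}

\begin{fact}[shadow lemma; \cite{Sul,Rob}]\label{f:shadow}
For every conformal $\nu$ there is $R$ such that $\nu\{\xi:(g|\xi)\ge|g|-R\}\asymp e^{-\delta|g|}$. Moreover, there is $M$ such that $\#\{g:|g|\le r\}\le Me^{\delta r}$ for all $r\ge0$.
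\end{fact}

\begin{fact}[\cite{Bow,Rob}]\label{f:gf}
Assume \textup{(G)}. Let $Y$ be the union of the geodesics from $\Gamma o$ to $\Gamma o\cup\Lambda$. There are $R>0$ and an invariant family of disjoint open horoballs, one at each parabolic point and all missing $\Gamma o$, with two properties. Every point of $Y$ outside the horoballs is within $R$ of $\Gamma o$. Every point of $Y$ on the boundary of the horoball of $\Pi_j$ is within $R$ of $\Pi_jo$.
\end{fact}

\begin{fact}[\cite{Dyn}]\label{f:martin}
Consider a transient irreducible walk with Green function $G$. Its Martin boundary consists of the pointwise limits $\mathsf M(\cdot,\xi)$ of $G(\cdot,y)/G(1,y)$ as $y$ leaves every finite set. The walk converges a.s.\ to a point of this boundary. The law $\nu_g$ of the limit, for the walk started from $g$, satisfies $d\nu_g/d\nu_1=\mathsf M(g,\cdot)$. The Martin boundary equipped with $\nu_1$ is the Poisson boundary.
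\end{fact}

\begin{fact}[\cite{Gou}]\label{f:gou}
For an irreducible walk on $\Gamma$ let $\ell=\lim\mathbb E|Z_n|/n$, so that $\ell=\infty$ iff $\mathbb E|Z_1|=\infty$. Then $\ell>0$, and $\mathbb P(|Z_n|\le vn)$ decays exponentially for each $v<\ell$.
\end{fact}

Let $\pi$ be the unitary representation $\pi(g)f(y)=f(yg)$ on $\ell^2(H\backslash\Gamma)$. For a finite symmetric measure $m$, put $\pi(m)=\sum_gm(g)\pi(g)$ and
\[\cE_m(f)=\tfrac12\sum_gm(g)\|f-\pi(g)f\|^2=\langle f,(|m|-\pi(m))f\rangle.\]
We use the following standard facts about irreducible symmetric walks \cite{Woe}. The spectral radius on $H\backslash\Gamma$ is
\[\limsup_n m^{*n}(H)^{1/n}=\|\pi(m)\|=1-\inf_{\|f\|=1}\cE_m(f).\]
The walk is recurrent iff $\inf\cE_m(f)=0$, the infimum being over finitely supported $f$ that equal $1$ at the base vertex. Finally, $\Gamma$ is non-amenable, so every irreducible walk on $\Gamma$ itself, symmetric or not, has spectral radius less than $1$.

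\section{An overview of the approach}\label{s:overview}
For comparison, Hermon's argument \cite{Her} has three steps. First, times are marked independently with a small probability, in such a way that the walker's orientation is uniform at each mark. This only multiplies the Green function by a constant. Second, a path and its reversal carry equal weight, so the chain seen at the marks is reversible. Third, this chain is compared with simple random walk, by routing each of its steps along a path.

Consider now a geodesic ray from $o$ towards a $\nu$-distributed point. By Fact \ref{f:shadow} it passes near $go$ with probability of order $K(1,g)$, where $K(g,h):=e^{-\delta d(go,ho)}$. Mark the orbit points near the ray at rate $\eps$. If the marked points formed a Markov chain, its Green function would be $I+\eps K$. Its kernel would therefore be
\begin{equation}\label{e:formal}
W=\eps K(I+\eps K)^{-1}=\eps K-\eps^2K^2+\cdots.
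\end{equation}
This matrix is symmetric, because a geodesic and its reversal have the same length. The issue is whether its entries are non-negative.

The ratio $W(1,g)/\eps K(1,g)$ plays the role of the probability of seeing no mark between $o$ and $go$. It should decay along the geodesic at a rate of order $\eps$. By \eqref{e:SH}, the memory of the geodesic fades at a rate $a$ that does not depend on $\eps$. So for small $\eps$ the memory is lost long before the ratio can reach zero. We make this precise with a Harnack inequality, proved by the usual continuity method.

Theorem \ref{t:boundary}(i) confirms this picture. Given its limit point, the walk visits each orbit point near the ray with probability of order $\eps$, and rarely visits distant ones. An analogue of Hermon's third step is carried out in \S\ref{s:p3}.

\section{Finding a positive kernel}\label{s:kernel}
In this section $(V,d)$ is a countable pseudo-metric space satisfying \eqref{e:SH}. We fix $s,M>0$ and assume that every closed ball of radius $r$ contains at most $Me^{sr}$ points. Put $K(x,y)=e^{-sd(x,y)}$ and
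\[\beta=\max\{2,2s/a\},\qquad C_1=\frac{Me^{s(3+2\kappa)}}{1-e^{-s}},\qquad C_2=\frac{2\beta C_1}{1-e^{-a/2}}.\]
Given a base point $o\in V$, write $|x|=d(o,x)$ and define
\begin{gather*}
k(z,y)=\frac{K(o,z)K(z,y)}{K(o,y)}=e^{-2s(|z|-(z|y))},\qquad \omega(x,y)=e^{a(|y|-(x|y))/2}\ge1,\\
\chi(z;x,y)=\min\big\{1,\beta e^{-a[(x|y)-(z|y)]}\big\}.
\end{gather*}

\begin{lemma}\label{l:geom}
For all $x,y,z\in V$ and all real $t$:
\begin{itemize}
\item[(a)] $\sum_{z:\,t\le(z|y)<t+1}k(z,y)\le C_1$. In particular, $\sum_zk(z,y)\le C_1(|y|+1)$.
\item[(b)] $k(z,y)-k(z,x)\le k(z,y)\chi(z;x,y)$.
\item[(c)] $\sum_z\omega(z,y)k(z,y)\chi(z;x,y)\le C_2\,\omega(x,y)$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Among the points being summed over, let $z_0$ be closest to $o$, and write $|z_0|=t+\tau$. Then $\tau\ge0$. Consider those $z$ in the sum with $j\le|z|-|z_0|<j+1$. By \eqref{e:hyp} we have $(z|z_0)\ge t-\kappa$, so $d(z,z_0)\le2\tau+j+1+2\kappa$. There are thus at most $Me^{s(2\tau+j+1+2\kappa)}$ such points. Each has $k(z,y)\le e^{-2s(\tau+j-1)}$. Summing over $j\ge0$ gives the first claim. The second follows because $0\le(z|y)\le|y|$.

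(b) Let $D=(x|y)-(z|y)$. By \eqref{e:SH}, $e^{-a(z|x)}\le e^{-a(z|y)}(1+e^{-aD})$. Hence
\[k(z,x)/k(z,y)\ge(1+e^{-aD})^{-2s/a}\ge1-\beta e^{-aD}.\]
The ratio is also non-negative.

(c) We have $\omega(z,y)=\omega(x,y)e^{aD/2}$ and $e^{aD/2}\chi(z;x,y)\le\beta e^{-a|D|/2}$. Apply (a) with $t=(x|y)+j$ and sum over $j\in\Z$.
\end{proof}

The next proposition is a relative of the theorem that strictly ultrametric matrices are inverses of $M$-matrices \cite{MMS}.

\begin{proposition}\label{p:kernel}
Let $0<\eps\le1/(4C_2)$. There is a unique non-negative matrix $W$ on $V$ with $\sum_{n\ge1}W^n=\eps K$, and it is symmetric. For every base point $o$, the function $u(y)=W(o,y)/\eps K(o,y)$ satisfies
\begin{gather}
u(y)=1-\eps\sum_zu(z)k(z,y),\label{e:eq}\\
u(x)\le2\omega(x,y)u(y),\label{e:harnack}\\
\tfrac14e^{-a|y|/2}\le u(y)\le1.\label{e:bounds}
\end{gather}
\end{proposition}
\begin{proof}
We first note that any non-negative $u$ satisfying \eqref{e:eq} and \eqref{e:harnack} also satisfies \eqref{e:bounds}. Indeed, \eqref{e:eq} gives $u\le1$, and then $u(o)\ge1-\eps C_1\ge\frac12$ by Lemma \ref{l:geom}(a). Now take $x=o$ in \eqref{e:harnack}.

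\emph{Finite $V$.} Whenever $I+\eps K$ is invertible, let $U=K(I+\eps K)^{-1}$ and $u(y)=U(o,y)/K(o,y)$. The matrix $U$ is symmetric, and the identity $U=K-\eps UK$ is \eqref{e:eq}. Let $\mathcal I$ be the set of $\eps\in[0,1/(4C_2)]$ such that $I+\eps K$ is invertible and, for every base point, $u$ is positive and satisfies \eqref{e:harnack}. Clearly $0\in\mathcal I$.

The set $\mathcal I$ is closed. On $\mathcal I$ the inverses $(I+\eps K)^{-1}=I-\eps U$ are bounded, by \eqref{e:bounds}. So $I+\eps K$ is invertible at a limit point of $\mathcal I$. There $u$ is non-negative and satisfies \eqref{e:eq} and \eqref{e:harnack}, and hence it is positive.

The set $\mathcal I$ is also relatively open. For $\eps\in\mathcal I$, Lemma \ref{l:geom}(b),(c) and \eqref{e:harnack} give
\begin{align*}
u(x)-u(y)&=\eps\sum_zu(z)\big[k(z,y)-k(z,x)\big]\\
&\le2\eps u(y)\sum_z\omega(z,y)k(z,y)\chi(z;x,y)\le\tfrac12\omega(x,y)u(y).
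\end{align*}
So \eqref{e:harnack} holds with $\frac32$ in place of $2$, and it survives small changes of $\eps$. Therefore $\mathcal I$ is the whole interval.

\emph{General $V$.} Exhaust $V$ by finite sets. They satisfy our hypotheses with the same constants. By a diagonal argument, the corresponding matrices $\eps U$ converge entrywise along a subsequence to a symmetric matrix $W$. The bounds \eqref{e:harnack} and \eqref{e:bounds} pass to the limit. So does \eqref{e:eq}, by Lemma \ref{l:geom}(a) and dominated convergence.

With $G=I+\eps K$, equation \eqref{e:eq} reads $G=I+WG$. Iterating it gives $G=\sum_{n<N}W^n+W^NG$. Hence $\sum_{n\ge0}W^n\le G$ and $\sum_NW^NG\le G^2$. The entries of $G^2$ are finite by Lemma \ref{l:geom}(a). Thus $W^NG\to0$ and $\sum_{n\ge0}W^n=G$.

If $W'$ is another non-negative solution, then $GW'=G-I$. Computing $WGW'$ in two ways gives $G-I-W'=G-I-W$, so $W'=W$.
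\end{proof}

We next show that $u$ loses a fixed proportion at every point lying near the way from $o$ to $y$.

\begin{lemma}\label{l:decay}
Suppose that $h_1,\dots,h_n\in V$ satisfy $|h_i|-(h_i|y)\le R$, and that the numbers $(h_i|y)$ are distinct. Then $u(y)\le\theta^n$, where $\theta=1-\frac\eps2e^{-(2s+a/2)R}$.
\end{lemma}
\begin{proof}
Let $F(t)=1-\eps\sum_{z:\,(z|y)<t}u(z)k(z,y)$. This function decreases from $1$ to $u(y)$. Fix $h=h_i$ and let $t=(h|y)$. By \eqref{e:eq},
\[F(t)-u(h)=\eps\sum_zu(z)\big[k(z,h)-\mathbf 1\{(z|y)<t\}k(z,y)\big].\]
Each bracket is at most $k(z,h)\chi(z;y,h)$. If $(z|y)<t$, this is Lemma \ref{l:geom}(b). Otherwise $(z|h)\ge t-\kappa$ by \eqref{e:hyp}, and so $\chi(z;y,h)=1$ because $\beta\ge2$. By \eqref{e:harnack} and Lemma \ref{l:geom}(c),
\[F(t)\le\big(1+\tfrac12\omega(y,h)\big)u(h)\le2e^{aR/2}u(h).\]
Since $k(h,y)\ge e^{-2sR}$, every $t'>t$ satisfies $F(t')\le F(t)-\eps u(h)k(h,y)\le\theta F(t)$. Apply this at each of the $n$ distinct values $(h_i|y)$.
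\end{proof}

\section{Proof of Theorem \ref{t:green}}\label{s:p1}
\begin{proof}[Proof of Theorem \ref{t:green}]
Apply Proposition \ref{p:kernel} to $V=\Gamma$ with the pseudo-metric $d(go,ho)$. Its hypotheses hold by Facts \ref{f:SH} and \ref{f:shadow}, and $C_2$ is bounded over $s\in[\delta,\delta+1]$. By uniqueness, $W$ is invariant under left translations. So $W(g,h)=\mu_s(g^{-1}h)$ for a measure $\mu_s$, which is the unique solution of \eqref{e:main}. It is symmetric because $W$ is, and positive by \eqref{e:bounds}.

Summing \eqref{e:main} over $g$ gives $\sum_{n\ge1}|\mu_s|^n=\eps P_\Gamma(s)$. This determines $|\mu_s|$ when $P_\Gamma(s)<\infty$, and otherwise shows that $|\mu_s|\ge1$. For $t>0$ let $m_t(g)=\mu_s(g)e^{-t|g|}$. The triangle inequality gives $m_t^{*n}(g)\le\mu_s^{*n}(g)e^{-t|g|}$. Thus $\sum_{n\ge1}|m_t|^n\le\eps P_\Gamma(s+t)<\infty$, and so $|m_t|<1$. Letting $t\downarrow0$ yields $|\mu_s|\le1$.
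\end{proof}

\begin{proof}[Proof of Corollary \ref{c:metric}]
For such a metric, balls of radius $r$ have cardinality comparable to $e^{\delta r}$, and word geodesics stay close to $d$-geodesics in the sense that their points $h$ satisfy $|h|-(h|g)\le R$ \cite{Coo,BHM}. The proof above therefore gives a symmetric probability measure $\mu$ satisfying \eqref{e:main} with $s=\delta$. Its walk hits $g\ne1$ with probability $\eps e^{-\delta|g|}/(1+\eps)$. Along a word geodesic from $1$ to $g$, the numbers $(h|g)$ go from $0$ to $|g|$ in bounded steps. Lemma \ref{l:decay} then gives $\mu(g)\le e^{-(\delta+c)|g|}$ for some $c>0$, which implies an exponential moment.
\end{proof}

\section{Proof of Theorem \ref{t:boundary}}\label{s:p2}
The following decomposition of geodesics is proved in \S\ref{a:chain}.

\begin{lemma}\label{l:chain}
Assume \textup{(S)} or \textup{(G)}. There are $R>0$ and $E\subset\Gamma$, with $\delta_E<\delta$, such that the following holds. Let $g\in\Gamma$ and let $\gamma$ be the unit speed geodesic from $o$ to $go$. Then there are $n=n(g)\ge1$, elements $1=h_0,\dots,h_n=g$ and times $0=\sigma_0\le\dots\le\sigma_n=|g|$ with
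\[w_i:=h_{i-1}^{-1}h_i\in E,\qquad d(h_io,\gamma(\sigma_i))\le R,\qquad\sigma_i-\sigma_{i-1}\ge2R+1\ \text{ for }i<n.\]
Under \textup{(G)} we may take $E=B(Q\cup\{1\})B$ with $B$ finite.
\end{lemma}

We have $|h_i|-(h_i|g)\le R$ and $|(h_i|g)-\sigma_i|\le R$. So Lemma \ref{l:decay} applies to $h_0,\dots,h_{n-1}$. It gives $\theta\in(0,1)$ such that
\begin{equation}\label{e:mudecay}
\mu_s(g)\le e^{-\delta|g|}\theta^{n(g)}\qquad\text{for all }g\in\Gamma,\ s\in[\delta,\delta+1].
\end{equation}
Let $\iota(g)$ be the least $n\ge0$ for which $g=w_1\cdots w_n$ with $w_i\in E$ and $\sum_i|w_i|\le|g|+3Rn$. In Lemma \ref{l:chain} we have $|w_i|\le\sigma_i-\sigma_{i-1}+2R$. Hence, for $0\le i\le n(g)$,
\begin{equation}\label{e:iota}
\iota(h_i)\le i\qquad\text{and}\qquad\iota(h_i^{-1}g)\le n(g)-i.
\end{equation}

\begin{lemma}\label{l:interp}
For every $\vartheta\in(0,1)$ there is $\eta>0$ such that $\sum_ge^{-(\delta-\eta)|g|}\vartheta^{\iota(g)}<\infty$.
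\end{lemma}
\begin{proof}
Fix $s'\in(\delta_E,\delta)$ and let $A=\max\{1,e^{3Rs'}P_E(s')\}$. Then $\sum_{\iota(g)=n}e^{-s'|g|}\le A^n$, and so $\sum_ge^{-s'|g|}(2A)^{-\iota(g)}\le2$. Choose $\alpha\in(0,1)$ with $(2A)^{-\alpha}\ge\vartheta$. Then choose $s''>\delta$ so that $\delta-\eta:=\alpha s'+(1-\alpha)s''$ is less than $\delta$. By H\"older's inequality, the sum in question is at most $2^\alpha P_\Gamma(s'')^{1-\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:boundary}]
(i) By \eqref{e:main} the walk is transient, and for $y\notin\{1,g\}$
\[G(g,y)/G(1,y)=e^{-\delta(|g|-2(g|y))}.\]
If $yo\to\xi\in\Lambda$, this tends to $e^{-\delta b_\xi(g)}$. Distinct points $\xi,\xi'\in\Lambda$ give distinct limits, because $b_\xi(g)-b_{\xi'}(g)\to-\infty$ as $go\to\xi$. Since $X$ is proper, the Martin boundary is $\Lambda$, and convergence to it is convergence in $X\cup\partial X$. By Fact \ref{f:martin} and the identity $\nu_g=g\nu_1$, the exit law $\nu_1$ is conformal. Hence $\nu_1=\nu$, and $(\Lambda,\nu)$ is the Poisson boundary. By the Markov property, the conditional expected number of visits to $g$ is $\eps e^{-\delta|g|}\frac{d\nu_g}{d\nu_1}(\xi)$. This is the stated expression.

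(ii) By \eqref{e:main}, $\eps\sum_{|g|\le r}e^{-\delta|g|}=\sum_{n\ge1}\mathbb P(|Z_n|\le r)$. By Fact \ref{f:gou} the right side is at most $r/v+O(1)$, for each $v\in(0,\ell)$. If $\ell<\infty$, then $|Z_n|/n\to\ell$ a.s.\ by the subadditive ergodic theorem, so the right side is at least $(1-o(1))r/\ell$. The limit is therefore $1/(\eps\ell)$.

(iii) Combine \eqref{e:mudecay}, the bound $\iota(g)\le n(g)$ and Lemma \ref{l:interp}.

Finally, suppose that a conformal measure is stationary for an irreducible walk with Green function $G'$. Then $g\mapsto e^{-\delta b_\xi(g)}$ is positive and harmonic for almost every $\xi$. By optional stopping, the walk hits $g$ with probability at most $e^{\delta b_\xi(g)}$. Fact \ref{f:shadow} allows us to choose $\xi$ with $(g|\xi)\ge|g|-R$. Thus $G'(1,g)\le G'(1,1)e^{2\delta R}e^{-\delta|g|}$. Since $G'(1,1)<\infty$ and $\sum_gG'(1,g)=\infty$, condition (D) holds.
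\end{proof}

\section{Proof of Theorem \ref{t:type}}\label{s:p3}
Summing \eqref{e:main} over $H$ gives
\begin{equation}\label{e:GH}
\sum_{n\ge0}\mu_s^{*n}(H)=1+\eps P_H(s).
\end{equation}
Part (i) is the case $s=\delta$.

\begin{proof}[Proof of Corollary \ref{c:normal}]
The hypothesis implies (D), so the $\mu$-walk on $\Gamma/N$ is recurrent. Let $L\le\Gamma/N$ be finitely generated. The image of $\mu$ charges each generator of $L$. Hence the Dirichlet form of simple random walk on $L$, evaluated at $f|_L$, is at most a constant times $\cE_\mu(f)$. So simple random walk on $L$ is recurrent, and Varopoulos' theorem \cite[Theorem 3.24]{Woe} applies.
\end{proof}

For the rest of this section assume (G), and write $\cE_Q(f)=\langle f,\Delta_Hf\rangle$. Constants are independent of $H$ and of $s\in[\delta,\delta+1]$. The next lemma is proved in \S\ref{a:cusp}.

\begin{lemma}\label{l:cusp}
If $\eps$ is small enough, then $\mu_s(q)\ge ce^{-s|q|}$ for all $q\in Q$, where $c>0$.
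\end{lemma}

\begin{lemma}\label{l:flow}
For $t\in[0,1]$ and $s=\delta+t$,
\[\big\langle f,(I-\pi(\mu_s))f\big\rangle\asymp t\|f\|^2+\cE_Q(f).\]
\end{lemma}
\begin{proof}
The left side equals $(1-|\mu_s|)\|f\|^2+\cE_{\mu_s}(f)$. For $t>0$, Fact \ref{f:shadow} gives $P_\Gamma(\delta+t)\le C/t$. Since $\mu$ has a finite first moment $m_1$, Jensen's inequality gives
\[\eps P_\Gamma(\delta+t)=\sum_{n\ge1}\mathbb Ee^{-t|Z_n|}\ge\sum_{n\ge1}e^{-tnm_1}\ge c/t.\]
By Theorem \ref{t:green} it follows that $1-|\mu_s|\asymp t$.

We have $\sum_{q\in Q}|q|e^{-\delta|q|}<\infty$. So Lemma \ref{l:cusp} yields $\cE_Q(f)\le C\cE_{\mu_s}(f)+Ct\|f\|^2$, which proves the lower bound.

It remains to show that $\cE_{\mu_s}\le C\cE_Q$. As in \cite{DSC,Her}, we route each step along a path, here the one provided by Lemma \ref{l:chain}. Let $\phi(g)=\|f-\pi(g)f\|^2$. By the Cauchy--Schwarz inequality, $\phi(g)\le n(g)\sum_i\phi(w_i)$. For each $i$ write $g=g'w_ig''$, where $g'=h_{i-1}$ and $g''=h_i^{-1}g$. Then $|g|\ge|g'|+|w_i|+|g''|-4R$, and $n(g)\ge\iota(g')+\iota(g'')$ by \eqref{e:iota}. The map $(g,i)\mapsto(g',w_i,g'')$ is injective, because $h_0,\dots,h_{n-1}$ are distinct. Using \eqref{e:mudecay} and $n\theta^n\le C\theta^{n/2}$, we obtain
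\[\cE_{\mu_s}(f)\le C\Big(\sum_ge^{-\delta|g|}\theta^{\iota(g)/2}\Big)^2\sum_{w\in E}e^{-\delta|w|}\phi(w).\]
The bracket is finite by Lemma \ref{l:interp}. Each $b\in B$ is a product of elements of $Q$, so $\phi(b)\le C\cE_Q(f)$. If $w=bqb'$, then $|w|\ge|q|-C$ and $\phi(w)\le3(\phi(b)+\phi(q)+\phi(b'))$. The last sum is therefore at most $C\cE_Q(f)$.
\end{proof}

\begin{proof}[Proof of Parts (ii) and (iii)]
For $t>0$, the left side of \eqref{e:GH} equals $\langle\mathbf 1_H,(I-\pi(\mu_s))^{-1}\mathbf 1_H\rangle$. Inversion reverses the order of positive operators. So, by Lemma \ref{l:flow}, this quantity is comparable to $\langle\mathbf 1_H,(t+\Delta_H)^{-1}\mathbf 1_H\rangle$. Also $1+\eps P_H\asymp P_H$, since $P_H\ge1$. This proves the two-sided bound. Letting $t\downarrow0$ gives the recurrence criterion. When $J=0$, the form $\cE_Q$ is comparable to the Dirichlet form of simple random walk, which gives Part (iii).
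\end{proof}

\section{Proof of Theorem \ref{t:gap}}\label{s:p4}
\begin{proof}
(i) We may assume that $\delta_H<\delta$. Let $\rho<1$ be the spectral radius of the $\mu$-walk on $\Gamma$, and define $v>0$ by $e^{\delta v}=\rho^{-1/2}$. We have both $\mu^{*n}(g)\le\rho^n$ and $\mu^{*n}(g)\le\eps e^{-\delta|g|}$. Use the first bound when $|g|\le vn$ and the second otherwise. For $0<\eta<\delta-\delta_H$ this gives
\[\mu^{*n}(H)\le Me^{-\delta vn}+\eps P_H(\delta-\eta)e^{-\eta vn}.\]
Hence $\rho_H\le e^{-v(\delta-\delta_H)}$. Since $\delta-\delta_H\le\delta$, the claim follows.

(ii) Let $m_\eta(g)=\mu(g)e^{\eta|g|}$. By Theorem \ref{t:boundary}(iii), for all small $\eta>0$,
\[\|\pi(m_\eta)\|\le\rho_H+\sum_g\mu(g)\big(e^{\eta|g|}-1\big)\le\rho_H+C\eta.\]
If $\rho_H<1$, take $\eta=c(1-\rho_H)$ with $c$ small, so that this norm is less than $1$. By the triangle inequality, $\mu^{*n}(g)e^{\eta|g|}\le m_\eta^{*n}(g)$. Therefore $\eps P_H(\delta-\eta)\le\sum_{n\ge1}m_\eta^{*n}(H)<\infty$, and so $\delta_H\le\delta-\eta$.

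(iii) Lemma \ref{l:flow} with $t=0$ gives $1-\rho_H\asymp\inf\mathrm{spec}\,\Delta_H$. Now apply (i) and (ii).
\end{proof}

\appendix
\section{Technical proofs}
\subsection{Decomposing a geodesic: proof of Lemma \ref{l:chain}}\label{a:chain}
Under (S), take $R$ from that condition and let $\Omega=\Gamma\bar B(o,R)$. Under (G), take $R$ from Fact \ref{f:gf} and let $\Omega$ be the complement of the horoballs. In both cases $\Omega$ is closed and contains $\Gamma o$, and every point of $\gamma$ in $\Omega$ is within $R$ of $\Gamma o$.

Put $L=2R+1$ and $B=\{b:|b|\le L+2R\}$. If $\sigma_{i-1}+L\ge|g|$, let $\sigma_i=|g|$. Otherwise let $\sigma_i$ be the first time $\sigma\ge\sigma_{i-1}+L$ with $\gamma(\sigma)\in\Omega$. Stop as soon as $\sigma_i=|g|$. Choose $h_io$ within $R$ of $\gamma(\sigma_i)$, with $h_0=1$ and $h_n=g$.

If $\sigma_i-\sigma_{i-1}\le L$, then $w_i\in B$. Otherwise let $\sigma'$ be the last time in $[\sigma_{i-1},\sigma_{i-1}+L]$ at which $\gamma$ is in $\Omega$. Then $\gamma$ avoids $\Omega$ during $(\sigma',\sigma_i)$.

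Under (S), choose $h'o$ within $R$ of $\gamma(\sigma')$. Then $h_{i-1}^{-1}h'\in B$ and $h'^{-1}h_i\in E_R$. So $E=B\cup BE_R$ works.

Under (G), this piece of $\gamma$ lies in a single horoball, which is the translate by some $h$ of the horoball of some $\Pi_j$. By Fact \ref{f:gf} its ends are within $R$ of $hpo$ and $hp'o$, for some $p,p'\in\Pi_j$. Hence
\[w_i=(h_{i-1}^{-1}hp)\,(p^{-1}p')\,((hp')^{-1}h_i)\in B\Pi_jB.\]
So $E=B(Q\cup\{1\})B$ works. In both cases $\delta_E<\delta$, because $B$ is finite.\qed

\subsection{Parabolic jumps: proof of Lemma \ref{l:cusp}}\label{a:cusp}
For $q$ in the finite set $S$ the claim follows from \eqref{e:bounds}. Let $q\in\Pi=\Pi_j$. By \eqref{e:eq} we have $u(q)\ge1-\eps\sum_zk(z,q)$. It is therefore enough to bound $\sum_{z\in\Gamma}k(z,q)$ uniformly in $q$ and $s$.

Let $\xi$ be the fixed point of $\Pi$ and let $\mathcal H$ be its closed horoball. For $z\in\Gamma$, the nearest point $x$ of $\mathcal H$ to $zo$ lies on the ray from $zo$ to $\xi$. By Fact \ref{f:gf}, $x$ is within $R$ of $po$ for some $p\in\Pi$. Write $z=pw$. Since $\mathcal H$ is convex, $d(y,zo)\ge d(y,x)+d(x,zo)-C$ for all $y\in\mathcal H$. The orbit $\Pi o$ lies at a constant distance from $\mathcal H$. Hence
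\[|z|\ge|p|+|w|-C\qquad\text{and}\qquad|q^{-1}z|\ge|p^{-1}q|+|w|-C.\]
It follows that
\[\sum_zk(z,q)\le CP_\Gamma(2\delta)\sum_{p\in\Pi}e^{-s(|p|+|p^{-1}q|-|q|)}.\]

The points $o$, $po$ and $qo$ lie on one horosphere about $\xi$. Apply \eqref{e:hyp} to $o$, $qo$ and $\xi$, with base point $po$. This gives $|q|\le\max\{|p|,|p^{-1}q|\}+2\kappa$. The last sum is thus at most
\[e^{2s\kappa}\sum_{p\in\Pi}e^{-s\min\{|p|,|p^{-1}q|\}}\le2e^{2s\kappa}P_\Pi(\delta),\]
which is finite because $\delta_\Pi<\delta$.\qed

\end{document}
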